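\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{exe}[teo]{Example}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
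\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Gr}{{\rm Gr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{A topological Ax-Schanuel theorem for ball quotients.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\tableofcontents

\section{Introduction.}

In \cite{UY}, Ullmo and Yafaev asked what remains of the hyperbolic Ax-Lindemann theorem \cite{KUY} when the Zariski topology is replaced by the usual one. They answered the question for totally geodesic subvarieties by means of Ratner's theory, and they also deduced a logarithmic Ax-Lindemann theorem from the Zariski density of monodromy. Both Ax-Lindemann theorems are now special cases of the Ax-Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}. On the topological side, Peterzil and Starchenko \cite{PS} treated algebraic flows on complex tori. Labourie and Mozes \cite{LM} recently proved that an algebraic flow on a compact ball quotient has totally geodesic closure. The aim of this paper is to pass from Ax-Lindemann to Ax-Schanuel in the usual topology.

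Let $\BB$ be the complex ball of dimension $n$ and $\Gamma$ a neat arithmetic lattice in $G={\rm PU}(n,1)$, not necessarily cocompact. Let $\pi\colon\BB\to S=\Gamma\backslash\BB$ be the uniformisation of the associated Shimura variety. An algebraic subset of $\BB$ is a union of analytic components of the intersection of $\BB$ with an algebraic variety.

For an irreducible subvariety $Y$ of $S$, let $\langle Y\rangle$ be the smallest weakly special subvariety containing $Y$, and put $\df(Y)=\dim\langle Y\rangle-\dim Y$. An irreducible subvariety $Y'\subset Y$ is \emph{atypical} if $\df(Y')<\df(Y)$. We use Ax-Schanuel in the following form.

\begin{teo}[Ax-Schanuel, \cite{MPT}]\label{AS}
Let $U$ be an irreducible analytic subset of $\BB$. Let $Z$ and $Y$ be the Zariski closures of $U$ and $\pi(U)$. Then $\dim Z\geq\dim U+\df(Y)$.
\end{teo}

This controls the Zariski closure of the flow which an algebraic subset of $\BB$ induces on a subvariety of $S$. Our main result determines its topological closure.

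\begin{teo}[Topological Ax-Schanuel]\label{main}
Let $Z\subset\BB$ and $Y_0\subset S$ be algebraic, and let $U$ be an irreducible analytic component of $Z\cap\pi^{-1}(Y_0)$. Let $Y$ be the Zariski closure of $\pi(U)$. Assume that $Y$ has no atypical subvariety of dimension at least $\dim U$. Then $\pi(U)$ is dense in $Y$ for the usual topology.
\end{teo}

\begin{cor}\label{cor1}
Let $Y\subset S$ be an irreducible subvariety without atypical subvarieties of positive dimension. Let $Z\subset\BB$ be algebraic and let $U$ be a component of $Z\cap\pi^{-1}(Y)$. Then the topological closure $\ol{\pi(U)}$ is an irreducible component of the intersection of $Y$ with a weakly special subvariety.
\end{cor}

The case $Y=S$ is the topological Ax-Lindemann theorem. For the Shimura varieties attached to division algebras of prime degree (Example \ref{simple}), no hypothesis on $Y$ remains.

\begin{cor}\label{cor2}
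Assume that $S$ has no proper weakly special subvariety of positive dimension. For every irreducible $Y\subset S$ and every algebraic $Z\subset\BB$, each component of positive dimension of $Z\cap\pi^{-1}(Y)$ has topologically dense image in $Y$.
\end{cor}

We expect the hypothesis on atypical subvarieties in Theorem \ref{main} to be unnecessary, but we have not been able to remove it. It enters through Lemma \ref{span}.

The density of $\pi(Z)$ in $S$ says nothing about an individual component $U$. Moreover $U$ is not an orbit of a group, and we know nothing about the monodromy group of $Y$ beyond its Zariski closure. Thus Ratner's theorem does not apply, and most of the paper is devoted to a substitute for it.

Suppose that $Y$ has codimension $k-1$. Let $\cX^\circ$ be the manifold of pairs formed by a smooth point of $Y$ and a complex $k$-plane tangent to $S$ and transverse to $Y$ at that point. The totally geodesic balls of dimension $k$ cut out a foliation of $\cX^\circ$ by curves. For $Y=S$ it is the tautological foliation studied in \cite{KM}.

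\begin{teo}\label{rigid}
Assume that $\langle Y\rangle=S$, that $2\leq\dim Y<n$, and that $Y$ has no atypical subvariety of positive dimension. A closed union of leaves in $\cX^\circ$ is either all of $\cX^\circ$, or consists of planes tangent to finitely many proper weakly special subvarieties.
\end{teo}

The proof replaces unipotent flows by Brownian motion on the leaves, as in Garnett \cite{Gar}. In Section 4 we obtain recurrence from plurisubharmonicity, following the pattern of Eskin and Margulis \cite{EM}. Section 5 is a drift argument. The idea of drift is that of Margulis \cite{Mar}, Ratner \cite{Rat} and Benoist--Quint \cite{BQ}; it was adapted to real hyperbolic manifolds of infinite volume in \cite{MMO} and \cite{LO}. Here there is no group to act, and we work instead with finite configurations of leaves, in the spirit of Furstenberg's microsets. Section 6 uses the principle that expansion of covectors gives an essential spectral gap, for which see DeWitt and Dolgopyat \cite{DD}. In Section 7 we deduce Theorem \ref{main} by rescaling at the boundary of $\BB$, a method used in \cite{Mok} and \cite{LM}.

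\section{Weakly special subvarieties and curves in the ball.}

\subsection{Balls.}
We view $\BB$ as the set of negative lines in a hermitian space $V$ of signature $(n,1)$. For $x\in\BB$, let $\hat x$ be a representative of norm $-1$. The metric is given by $\cosh d(x,y)=|\ip{\hat x}{\hat y}|$, and $B(x,r)$ is the open metric ball. The Hodge norm at $x$ is
$$\|v\|_x^2=\ip vv+2|\ip v{\hat x}|^2,$$
and $\log\|v\|_x$ is $1$-Lipschitz in $x$. We write $\Delta$ for the Laplacian of the induced metric on a complex curve. If $v\neq0$ is negative or isotropic, then
\begin{equation}\label{lap}
\Delta\log|\ip{\hat z}v|=2,\qquad \big|\nabla\log|\ip{\hat z}v|\big|\leq1 .
\end{equation}

A \emph{$k$-ball} is a non-empty intersection of $\BB$ with a projective subspace of dimension $k$. We use the same letter for the corresponding subspace of $V$. A ball is \emph{special} if $0<k<n$ and its stabiliser in $\Gamma$ acts on it with finite covolume. There are countably many special balls. Their images are the proper weakly special subvarieties of positive dimension (see \cite{Moo}). A \emph{finite family} is a finite union of $\Gamma$-orbits of special balls. Such a family is locally finite.

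We use the following fact (\cite{CG}, Section 4.4). Let $J$ be a connected Lie subgroup of $G$ without fixed point in $\ol\BB$. Then $J$ is the almost direct product of a compact group and a simple group, and it acts transitively on a smallest invariant totally geodesic submanifold $M_J$. Either $M_J$ is a ball, or it is totally real. The latter means that it comes from a real subspace of $V$ on which the hermitian form is real.

Let $\xi\neq0$ be isotropic. We call the functions $\ip zv/\ip z\xi$ \emph{$\xi$-affine}. They are the affine functions in the Siegel model with $\xi$ at infinity,
$$\BB=\{(\tau,u)\in\CC\times\CC^{n-1}:\ \rho^2:=\Im\tau-|u|^2>0\}.$$
For $x=(\tau_x,u_x)$, the element $g_x\in G$ defined by
\begin{equation}\label{gx}
g_x(\tau,u)=\big(\tau_x+\rho(x)^2(\tau-i)+2i\rho(x)\,u\cdot\ol{u_x},\ u_x+\rho(x)u\big)
\end{equation}
sends $(i,0)$ to $x$ and multiplies $\rho$ by $\rho(x)$.

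\subsection{Ax-Schanuel for flat bundles.}
Let $\Gr$ be the Grassmannian of $(k+1)$-planes in $V$. The flat bundle $\Gamma\backslash(\BB\times\Gr)$ has a canonical algebraic structure.

\begin{prop}\label{flatAS}
Let $\Sigma$ be an algebraic subvariety of $\Gamma\backslash(\BB\times\Gr)$. Suppose that $\Sigma$ contains the image of $\cC\times\{Z\}$, where $\cC$ is an irreducible analytic curve lying in no special ball. Then $\dim\Sigma>\dim\Gr$.
\end{prop}
\begin{proof}
Consider the flat principal ${\rm PGL}(V)$-bundle on $S$. Theorem A of \cite{BCFN} (see also \cite{BT}) says that a subvariety containing a horizontal curve has dimension greater than $\dim{\rm PGL}(V)$, unless the curve projects into a subvariety of $S$ whose monodromy is not Zariski dense. By the theorem of Deligne and Andr\'e (see \cite{Moo}), such a subvariety of $S$ lies in a proper weakly special one. Apply this to the inverse image of $\Sigma$ under the orbit map of $Z$.
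\end{proof}

\subsection{Curves.}
From now on a \emph{curve} is an irreducible closed analytic subset $\cC\subset\BB$ of dimension one. We put $\partial\cC=\ol\cC\cap\partial\BB$. Let $S_0\subset S$ be the compact complement of disjoint horoball neighbourhoods of the cusps.

\begin{lem}\label{jensen}
Let $f_1,f_2,\dots$ be holomorphic on $\BB$ and continuous on $\ol\BB$, none of them vanishing identically on $\cC$. The points of $\partial\cC$ which are not cusps and at which no $f_j$ vanishes are dense in $\partial\cC$. Each of them is a limit of points of $\cC$ lying over $S_0$.
\end{lem}
\begin{proof}
A cusp is the zero set in $\ol\BB$ of an affine function. We add these functions to the list. Let $x\in\cC$ be a point at which no $f_j$ vanishes. By the maximum principle, $x$ is in the polynomial hull of $\partial\cC$. It therefore has a Jensen measure on $\partial\cC$ (\cite{Gam}, Chapter II), which gives no mass to the zeros of the $f_j$. When $x$ tends to $\zeta\in\partial\cC$, this measure tends to the Dirac mass at $\zeta$. This proves the first assertion.

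In particular $\cC$ lies in no horoball, so it meets the boundary of every horoball that it meets. Near a point which is not a cusp, the cuspidal horoballs have small euclidean diameter. The second assertion follows.
\end{proof}

The lemma applies to polynomials in the Siegel coordinates, after division by a power of $\tau+i$. It also shows that $\partial\cC$ has no isolated point.

\begin{lem}\label{limit}
Suppose that curves $\cC_j$ converge, locally in the Hausdorff sense, to a subset of an analytic set $D$ of pure dimension one. Then the limit is a union of components of $D$.
\end{lem}
\begin{proof}
The limit has no isolated point, because a curve is connected and non-compact. Suppose that it contains a smooth point of $D$. Choose a polydisc $P\times P'$ around this point in which $D=P\times\{0\}$. For large $j$, the projection of $\cC_j\cap(P\times P')$ to $P$ is proper, hence surjective. So the limit contains $P\times\{0\}$.
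\end{proof}

\section{The tautological foliation.}

In Sections 3 to 6, $Y$ is as in Theorem \ref{rigid}. Its codimension is $k-1$ with $k\geq2$. We put $m=n-k=\dim Y-1$ and $\wt Y=\pi^{-1}(Y)$.

\subsection{Leaves.}
Let $\cG\subset\Gr$ be the set of $k$-balls, and put
$$\cX=\Gamma\backslash\{(x,Z): Z\in\cG,\ x\in Z\cap\wt Y\}.$$
This is a Grassmann bundle over $Y$, of dimension $\dim\Gr+1$. Let $\Sigma$ be the proper algebraic subset where $\wt Y$ is singular or not transverse to $Z$. Then $\cX^\circ=\cX\setminus\Sigma$.

We do not distinguish between subsets of $\cX$ and $\Gamma$-invariant sets of pairs $(x,Z)$. The map $(x,Z)\mapsto Z$ is a submersion on $\cX^\circ$. The \emph{leaves} are the connected components of its fibres, which we also view as subsets of $\BB$. A union of leaves is called \emph{saturated}. For a finite family $\cP$, let $\cX(\cP)$ be the set of $(x,Z)$ such that $Z$ is contained in a member of $\cP$. It is a proper closed analytic subset of $\cX$.

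\begin{lem}\label{span}
\begin{enumerate}
\item The Zariski closure of a curve in $\wt Y$ has dimension at least $k$. For $Z\in\cG$, every component of $Z\cap\wt Y$ is a curve, and is Zariski dense in $Z$.
\item There is a finite family $\cP_0$ such that $\{x:(x,Z)\in\Sigma\}$ is discrete whenever $Z$ lies in no member of $\cP_0$.
\end{enumerate}
\end{lem}
\begin{proof}
Every irreducible $Y'\subset Y$ of positive dimension has $\df(Y')\geq k-1$. So (1) follows from Theorem \ref{AS}.

The points of $\Sigma$ which are not isolated in their fibre over $\cG$ form a closed analytic set $\Sigma'$. By Proposition \ref{flatAS}, a curve contained in a fibre of $\Sigma$ lies in a special ball. By (1), so does the corresponding $Z$. By Baire's theorem, each irreducible component of $\Sigma'$ lies in some $\cX(\cP)$. Each component contains a whole curve, and hence meets the compact part of $\cX$ lying over $S_0$. Thus there are finitely many components.
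\end{proof}

\subsection{Charts.}
A \emph{chart} is a map $q\colon\BB\to\CC^m$ of the form
$$q(z)=\big(\ip z{p_i}/\ip z\xi\big)_{1\leq i\leq m},$$
where the $p_i$ are orthonormal and $\xi\neq0$ is isotropic and orthogonal to them. The fibres of $q$ are $k$-balls. The composite of a chart with a translation, a complex homothety or a unitary map is a chart.

For $x\in\wt Y$, we write $q[x]$ for the point of $\cX$ formed by $x$ and the fibre of $q$ through $x$. The \emph{height} of $x$ is $\rho(x)=\rho_q(x)=|\ip{\hat x}\xi|^{-1}$. We compare charts by means of
$$q^x=\frac{q-q(x)}{\rho_q(x)},\qquad [q,q']_x=\sup_{B(x,1)}|q^x-q'^x| .$$
In suitable ball coordinates centred at $x$ we have
\begin{equation}\label{coord}
q^x(z)=\frac{(z_1,\dots,z_m)}{1-z_n},\qquad \frac{\rho(z)}{\rho(x)}=\frac{\sqrt{1-|z|^2}}{|1-z_n|}.
\end{equation}
Thus $q^x$ amounts to an orthonormal $(m+1)$-frame at $x$, and $[q,q']_x$ is comparable to the distance between the two frames.

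We say that $y$ is \emph{$\kappa$-below} $x$ if $d(x,y)\leq\log(\rho(x)/\rho(y))+\kappa$. A path is \emph{$\kappa$-descending} if each of its points is $\kappa$-below all the earlier ones.

\begin{lem}\label{descent}
Fix $\kappa$ and a compact set $K'\subset\cX^\circ$. There is $r>0$ with the following properties. Let $y$ be $\kappa$-below $x$ for a chart $q$, and let $q'$ be a chart such that $\epsilon=[q,q']_x$ is small enough.
\begin{enumerate}
\item If $\ell$ is a $\xi$-affine function on a ball containing $x$ and $y$, then $|\ell(y)-\ell(x)|\ll|d\ell|_x$.
\item $[q,q']_y\ll\epsilon$.
\item Suppose that $x$ is joined to $y$ by a $\kappa$-descending path in a fibre of $q|_{\wt Y}$, along which $q[\cdot]\in K'$. Let $z\in\wt Y\cap B(y,r)$. Then $q'[z]\in\cX^\circ$, and its leaf contains a point $z'$ with
$$d(x,z')\ll\epsilon+d(y,z)\rho(y)/\rho(x).$$
\end{enumerate}
\end{lem}
\begin{proof}
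In the coordinates \eqref{coord} we have $|1-y_n|\geq e^{-\kappa}$. Since $\ell(z)=\ell(x)+d\ell_x(z)/(1-z_n)$, this gives (1).

It also shows that $q^x-q'^x$ has euclidean $C^1$-norm $O(\epsilon)$ on $B(y,1)$, and that the heights of $y$ for $q^x$ and $q'^x$ have ratio $1+O(\epsilon)$. The euclidean diameter of $B(y,1)$ is $O(\rho(y)/\rho(x))$. This gives (2).

In (3) we have $q^x(y)=0$, hence $|q'^x(z)|\ll\epsilon+d(y,z)\rho(y)/\rho(x)$. Seen from $x$, the fibre $Z'$ of $q'$ through $z$ is therefore within this distance of the fibre containing the path, up to a constant. By (2), the corresponding estimate holds at every point of the path. The map to $\cG$ is a submersion, uniformly near $K'$. So for small $\epsilon$ and $r$ the path can be followed backwards in $Z'\cap\wt Y$, starting from $z$.
\end{proof}

\section{Brownian motion on the leaves.}

\subsection{A subharmonic norm.}
Choose a smooth proper function $\beta\colon S\to(-\infty,0]$ which equals $\log|\ip{\hat z}\xi|$ deep in each cusp $\xi$. By \eqref{lap}, $\Delta\beta=2$ outside a compact neighbourhood $S_1$ of $S_0$.

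Let $Z\in\cG$ and let $A\neq0$ be a semi-positive hermitian form on the vector space $Z$. For $x\in Z$, its trace with respect to the Hodge norm is
$$\|A\|_x=\tr A+2A(\hat x),$$
where $\tr A$ is the trace with respect to the indefinite form.

\begin{lem}\label{psi}
There are $c_0,c_1>0$ and a smooth $\Gamma$-invariant function $(x,Z,A)\mapsto\psi_A(x)$, defined for $x\in Z$, with the following properties. The difference $\psi_A(x)-\log\|A\|_x$ is unchanged when $A$ is rescaled, and is bounded over compact subsets of $S$. The function $\psi_A$ is $c_1$-Lipschitz on $Z$, and $\Delta\psi_A\geq c_0$ along the leaves.
\end{lem}
\begin{proof}
Suppose that $\|A\|_x=1$, and let $e$ be a unit tangent vector to $Z$ at $x$. Put $a=A(e)$ and $b=A(\hat x)$, so that $a+b\leq1$. At the point $\hat x+te$ we have
$$\|A\|=1+4\Re\big(tA(e,\hat x)\big)+2(a+b)|t|^2+O(|t|^3).$$
Hence $\partial_t\partial_{\bar t}\log\|A\|\geq2(a+b)-4ab\geq b$ at $t=0$. So $\log\|A\|$ is plurisubharmonic on $Z$. At points of $\wt Y$ it is strictly so outside
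$$\cN=\{(x,Z,A): x\in Z\cap\wt Y,\ A(\hat x)=0\}.$$
Here and below $A$ is taken up to scaling. By Lemma \ref{span}(1), the fibres of $\cN$ over the parameters $(Z,A)$ are discrete.

Near a point $(x_0,Z_0,A_0)$ of $\cN$, multiply $|z-x_0|^2$ by a cut-off function of $z$ and by a cut-off function of $(Z,A)$. By discreteness, we can arrange that the transition region of the first misses $\cN$ over the support of the second. Now sum the $\Gamma$-translates of finitely many such products. We get a function $h$, compactly supported modulo $\Gamma$, which is plurisubharmonic in $z$ near $\cN$, and strictly so near the part of $\cN$ over $S_1$. Take
$$\psi_A=\log\|A\|+\eta h+\eta'\beta,$$
with $\eta>0$ small and $\eta'>0$ much smaller.
\end{proof}

We enlarge $c_1$ so that $\beta$ is $c_1$-Lipschitz as well.

\subsection{Tracks.}
Fix a finite family $\cP\supset\cP_0$ and put $\cX^*=\cX^\circ\setminus\cX(\cP)$. By Lemma \ref{span}, a leaf in $\cX^*$ is a curve with a discrete set removed. Consider the Brownian motion $x_t$ with generator $\Delta$ on such a leaf. It is defined for all time, since discrete sets are polar and \eqref{lap} prevents explosion.

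\begin{prop}\label{steps}
For every large $T$, there are constants $R,\kappa$ and compact sets $K_0\subset K\subset K'\subset\cX^*$, with $K_0$ in the interior of $K$, such that the following holds for every chart $q$.

Call \emph{step} a path in a fibre of $q|_{\wt Y}$ of diameter at most $R$, along which $q[\cdot]$ starts in $K$, stays in $K'$ and ends in $K_0$, and whose final height is at most $e^{-T}$ times its initial height.
\begin{enumerate}
\item Let $q[x]\in K$ and let $A$ be given. Stop the Brownian motion from $x$ at the first time $\sigma\geq T$ at which it is in $K_0$. With probability at least $1/2$, it describes a step and $\psi_A(x_\sigma)\geq\psi_A(x)+1$.
\item Every concatenation of steps is $\kappa$-descending.
\item Every $q[x]\in\cX^*$ is joined to $K_0$ by a $\kappa$-descending path in its leaf.
\end{enumerate}
\end{prop}
\begin{proof}
By It\^o's formula and Doob's inequality, each of the following events has probability $1-O(1/T)$, uniformly in the starting point $x$:
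\begin{itemize}
\item the motion stays in $B(x,3T)$ up to time $T$;
\item $-\log\rho$ has increased by at least $3T/2$ at time $T$;
\item a given $c_1$-Lipschitz function, with Laplacian at least $\min(c_0,2)$ on $B(x,3T)$, has increased by at least $2c_1+1$ at time $T$.
\end{itemize}

For $W\in\cP$, let $A_W$ be the square of the norm of the projection $Z\to W^\perp$. Put $\psi_W=\psi_{A_W}$, with value $-\infty$ if $Z\subset W$. Note that $\|A_W\|_x\geq\sinh^2d(x,W)$. For constants $l_1,l_2$, the set
$$\Omega_s=\{\beta\geq-l_1-s,\ \ \psi_W\geq-l_2-s\text{ for all }W\in\cP\}$$
is compact in $\cX\setminus\cX(\cP)$.

Choose $l_1$ so that $\beta>-l_1+6c_1T$ on $S_1$. Every $k$-ball has points over $S_0$, so it lies in at most $N$ members of $\cP$, where $N$ depends only on $\cP$. By compactness and local finiteness, we can choose $l_2$ so that, at any point with $\beta\geq-l_1-2c_1$, at most $N$ of the $\psi_W$ are less than $-l_2+3c_1T$.

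Start at a point of $\Omega_{2c_1}$. Impose the first two events. Impose the third for these $\psi_W$, for $\psi_A$, and for $\beta$ if $\beta(x)<-l_1+3c_1T$. These are at most $N+4$ events. For large $T$ they all occur with probability at least $3/4$, and then the motion is in $\Omega_0$ at time $T$.

There is a compact set $K_0\subset\Omega_{c_1}\cap\cX^\circ$ which is met by every leafwise path from a point $y\in\Omega_0$ by the time it leaves $B(y,1)$. Otherwise a limit of such paths would be a non-trivial continuum in a fibre of $\Sigma$, contrary to Lemma \ref{span}(2). Let $K\subset\Omega_{2c_1}\cap\cX^\circ$ be a compact neighbourhood of $K_0$, and put $R=6T+2$.

By \eqref{lap}, the exit time from a unit ball has bounded expectation. So, after discarding a set of probability $1/8$, we have $\sigma\leq T'$ for a fixed $T'$. The diffusion on $\cX^*$ has smooth coefficients and does not explode. Hence there is a compact $K'\subset\cX^*$ in which it stays up to time $T'$ with probability at least $7/8$, from any point of $K$. This proves (1).

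Consider a concatenation of paths of diameter at most $R$, each dividing the height by at least $e^T$. Prolonged backwards by the geodesic ray to $\xi$, it is a uniform quasi-geodesic. By the Morse lemma, it stays at bounded distance from the geodesic joining $\xi$ to any of its later points. Along that geodesic $-\log\rho$ grows at unit speed. This proves (2).

For (3), concatenate Brownian paths of duration $T$ satisfying the events above. First increase $\beta$ until it is at least $-l_1$. Then increase the small $\psi_W$ until $\Omega_0$ is reached, and finally go to $K_0$. The argument for (2) applies to this path.
\end{proof}

A concatenation of steps will be called a \emph{track}, and the ends of the steps are its \emph{stops}. An infinite track converges to a point of $\partial\BB$ different from $\xi$. Note that if $\ell$ is $\xi$-affine, then $|d\ell|_x\to0$ when $x$ tends to such a point.

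\subsection{The boundary of a leaf.}
The next lemma is where the assumption $k\geq2$ is used.

\begin{lem}\label{nonreal}
Let $\cC\subset Z$ be the closure in $\BB$ of a leaf in $\cX^*$. Let $\xi\in\partial Z$, and let $\ell$ be a non-constant $\xi$-affine function on $Z$. Then $\ell$ takes a non-real value on $\partial\cC\setminus\{\xi\}$.
\end{lem}
\begin{proof}
Suppose not. From any point of the leaf, descend to $K_0$ and follow an infinite track. Lemma \ref{descent}(1) gives
\begin{equation}\label{im}
|\Im\ell(x)|\ll|d\ell|_x\qquad(x\in\cC).
\end{equation}
In Siegel coordinates $(\tau,u)\in\CC\times\CC^{k-1}$ on $Z$, write $\ell=a\tau+b\cdot u+c$. By \eqref{gx},
$$\ell\circ g_x-\ell(x)=\rho(x)^2a(\tau-i)+\rho(x)(b+2ia\,\ol{u_x})\cdot u .$$
By Lemmas \ref{span}(1) and \ref{jensen}, there are points $x_j\in\cC$ over $S_0$ tending to a finite boundary point $\zeta$ with $b':=b+2ia\,\ol{u_\zeta}\neq0$.

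Pass to a subsequence. By \eqref{im}, the functions $(\ell\circ g_{x_j}-\Re\ell(x_j))/\rho(x_j)$ tend to $\ell'=b'\cdot u+c'$. The $g_{x_j}$ converge modulo $\Gamma$ to some $g$. By Lemma \ref{limit}, the limit of the curves $g_{x_j}^{-1}\cC$ contains a component $\cC'$ of $Z\cap g^{-1}\wt Y$. On $\cC'$ we have
$$|\Im\ell'|\ll|d\ell'|\ll\rho\leq|\tau|^{1/2}.$$
For $\epsilon>0$, the harmonic functions $\pm\Im\ell'-\epsilon\Re(-i\tau)^{2/3}$ therefore have non-positive upper limit at each point of $\partial\cC'$, including infinity. By the maximum principle, $\Im\ell'=0$ on $\cC'$. So $\ell'$ is constant on $\cC'$, contrary to Lemma \ref{span}(1).
\end{proof}

\section{Drift.}

Let $\cM\subset\cX^\circ$ be a closed saturated set which is contained in no $\cX(\cP)$. In this section we prove the following.

\begin{prop}\label{disc}
There are a chart $q$ and a non-empty open set $O\subset\wt Y$ such that $q[z]\in\cM\setminus\cX(\cP_0)$ for all $z\in O$.
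\end{prop}

\subsection{Full charts and patterns.}
Let $0\leq d\leq m$ and $e=m-d$. For a chart $q$, let $\bar q\colon\BB\to\CC^e$ be formed by its last $e$ components. Let $Z_q$ be the $(k+d)$-ball $\bar q^{-1}(0)$, and $\Pi$ the orthogonal projection of $V$ onto $Z_q^\perp$. We say that $q$ is \emph{full at $x$ with radius $s$} if
$$q[z]\in\cM\quad\text{for all } z\in Z_q\cap\wt Y\cap B(x,s).$$

Let $d(\cP)$ be the largest $d$ for which some chart $q$ is full, with positive radius, at a point $x\in Z_q\cap\wt Y$ such that $q[x]\notin\cX(\cP)$. By assumption $d(\cP)\geq0$. \emph{Choose $\cP\supset\cP_0$ so that $d=d(\cP)$ is minimal.} It is enough to prove that $d=m$. We suppose that $d<m$ and seek a contradiction.

Fix $T\geq2$ and the other data of Proposition \ref{steps}, and let $r$ be as in Lemma \ref{descent}. From now on \emph{full} means full with radius $r$. We use three remarks.
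\begin{itemize}
\item Along a compact path in a leaf, fullness with a positive radius at one end gives fullness with a positive radius at the other. This is uniform for nearby charts.
\item Let $q'$ be full with radius $s$ at the start of a track for $q$, with $[q,q']$ small there in terms of $s$. By Lemma \ref{descent}(3), $q'$ is full along the track once the height has dropped by a factor depending only on $s$.
\item Fullness passes to limits of pairs $(x,q)$ with $q[x]$ near $K'$. Indeed, $q|_{\wt Y}$ is a submersion on $B(x,r)$ and $\cM$ is closed.
\end{itemize}

\begin{defini}
Let $F\subset\CC^e$ be finite. A pair $(x,q)$ with $q(x)=0$ and $q[x]\in K_0$ \emph{carries $F$ with error $\alpha$} if, for each $w\in F$, there is a chart $q_w$, full at $x$, such that
$$\bar q_w=\bar q-w,\qquad [q,q_w]_x\leq\alpha .$$
The set $F$ is an \emph{$\alpha$-pattern} if this happens with $\rho_q(x)$ arbitrarily large. It is a \emph{pattern} if it is an $\alpha$-pattern for every $\alpha>0$.
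\end{defini}

If $(x,q)$ carries $F$ with a small error $\alpha$, then all stops of a track from $x$, except for a bounded number at the beginning, carry $F$ with error $O(\alpha)$.

\begin{lem}\label{closure}
Let $F_j$ be $\alpha_j$-patterns with $\alpha_j\to0$. Let $\lambda_j\in\CC^\times$ and $\mu_j\in\CC^e$. Every finite set $F$ of limits of sequences $w_j\in\lambda_jF_j+\mu_j$ is a pattern.
\end{lem}
\begin{proof}
To multiply an $\alpha$-pattern by $\lambda$, multiply all the charts by $\lambda$. To translate it by $\mu$, replace $q$ by $q+(0,\mu)$. Replace $x$ by a point of $\wt Y$ at distance $O(|\mu|/\rho(x))$ where the new chart vanishes, and make a bounded number of steps. The error becomes $O(\alpha)$.

Finally, let $H>0$. For each $j$, start high enough and follow a track to its first stop of height at most $H$. Pass to the limit modulo $\Gamma$, translating the first $d$ components of the charts $q_w$ to keep them bounded. The limit carries $F$ with error $0$ at a height $\asymp H$.
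\end{proof}

\begin{lem}\label{two}
There is a pattern $\{0,v\}$ with $v\neq0$.
\end{lem}
\begin{proof}
Let $\cF$ be the set of pairs $(x,q)$ such that $q=q^x$, $q[x]\in K_0$ and $q$ is full at $x$. It is compact modulo $\Gamma$. We first show that $Z_q$ is not locally constant on $\cF$.

Suppose that it is. Then the balls $Z_q$ which occur form finitely many $\Gamma$-orbits. For each such ball, the corresponding points $x$ lie at bounded distance from an orbit of its stabiliser in $\Gamma$.

Let $q$ be any chart which is full with positive radius at $x\in Z_q$, with $q[x]=(x,Z)\in\cX^*$. Let $\cC$ be the closure of the leaf. From a point of the leaf close to $\zeta\in\partial\cC\setminus\{\xi\}$, we can descend to a stop at which $q$ is full. By Lemma \ref{descent}(1), this stop is still close to $\zeta$. So $Z_q$ is one of the balls above, and $\partial\cC$ is contained in the limit set of its stabiliser $\Lambda\subset\Gamma$.

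In particular $\Lambda$ is non-elementary. Let $J$ be the identity component of its real Zariski closure. Then $M_J\subset Z_q$ and $\partial\cC\subset\partial M_J$. If $M_J$ were totally real, real representatives $\xi_1,\xi_2$ of two points of $\partial\cC$ would give a function $\ip z{\xi_2}/\ip z{\xi_1}$ contradicting Lemma \ref{nonreal}. So $M_J$ is a ball. It contains $\cC$ by the maximum principle, and hence contains $Z$.

The Zariski closure of $\Lambda$ in the $\QQ$-group defining $\Gamma$ is defined over $\QQ$, and its radical has compact real points. By the theorem of Borel and Harish-Chandra, $M_J$ is special. It depends only on $Z_q$. Adding these balls $M_J$ to $\cP$ gives a finite family $\cP'$ with $d(\cP')<d$, contrary to the choice of $\cP$.

There is therefore a sequence $(x_j,q_j)\to(x,q)$ in $\cF$ with $Z_{q_j}\neq Z_q$. Moving $x_j$ slightly in $Z_{q_j}\cap\wt Y$, we may assume that the fibre of $q_j$ through $x_j$ is not contained in $Z_q$. On this fibre put $A_j(z)=\ip{\Pi z}{\Pi z}$. Then
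$$\|A_j\|_y=\tr A_j+2\sinh^2d(y,Z_q),\qquad|\tr A_j|\leq\|A_j\|_{x_j}\to0 .$$
By Proposition \ref{steps}(1), there is a track for $q_j$ along which $\|A_j\|$ tends to infinity. At each step $\|A_j\|$ changes by a bounded factor. Given a small $\delta$, there is thus, for large $j$, a stop $y_j$ with
$$|\bar q(y_j)|/\rho_q(y_j)=\sinh d(y_j,Z_q)\asymp\delta .$$
The number of steps before $y_j$ tends to infinity. So $q$ and $q_j$ are both full at $y_j$, and $[q_j,q]_{y_j}\to0$. A limit modulo $\Gamma$ of the pairs $(y_j,q_j^{y_j})$ carries a set $\{0,w\}$ with $|w|\asymp\delta$, with error $0$ and at height $1$. After a rotation and a dilation, it carries $\{0,v\}$, for a fixed unit vector $v$, at a height $\asymp1/\delta$.
\end{proof}

\subsection{Doubling a pattern.}
Let $L\subset\CC^e$ be a real subspace with $L\cap iL=0$, and let $v\neq0$. In this subsection the implied constants may depend on $L$ and $v$. They do not depend on $F$, $\alpha$, $\delta$ or $\epsilon$.

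\begin{prop}\label{double}
Let $\alpha,\delta>0$ be small and let $F$ be an $\alpha$-pattern. There is a map $s(w)=\lambda w+\mu$ such that
$$|\lambda-1|+|\mu|\ll\delta,\qquad\max_{w\in\{0,v\}}\dist(s(w)-w,L)\gg\delta,$$
and such that $F\cup s(F)$ is an $O(\alpha+\delta)$-pattern.
\end{prop}

We need two lemmas. The first finds two copies of $F$ at a prescribed distance from each other. We write $p_i^*,\xi^*,\Pi^*$ for the data of a chart $q^*$.

\begin{lem}\label{pair}
For every small $\epsilon>0$, there are pairs $(x,q)$ and $(x^*,q^*)$ carrying $F$ with error $O(\alpha)$, and a point $y$ of height $\asymp1$ on a track from $x$, such that $d(x,x^*)\leq r/4$ and
\begin{gather}
\|\xi^*-\xi\|_y+\max_i\|p^*_i-p_i\|_y\ll\epsilon,\label{bottom}\\
\rho_q(x)\big(\|\xi^*-\xi\|_x+\|\Pi^*-\Pi\|_x\big)\asymp\delta.\label{middle}
\end{gather}
\end{lem}
\begin{proof}
Take a pair carrying $F$ at a large height $e^H$. Consider the tracks issued from it, ended at their first stop of height at most $1$. Brownian motion describes such a track with probability at least $2^{-H/T-1}$. By \eqref{lap}, the function $1/\cosh d(y,\cdot)$ is superharmonic on the leaves. So if $y$ has height at most $1$, the probability of entering $B(y,1)$ is $O(e^{-H})$. Hence there are $\gg e^{H/2}$ tracks whose endpoints are $1$-separated.

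Translate each of them by an element of $\Gamma$ so that it ends in a fixed compact set. The endpoints and the vectors $p_i,\xi$ then range over a compact set. We keep a set $\cA$ of at least $c_\epsilon e^{H/2}$ translated tracks for which these data are within $\epsilon$ of each other. The elements of $\Gamma$ used are distinct. So the starting points of these tracks are distinct points of one $\Gamma$-orbit, which lies over a fixed compact subset of $S$.

For $a\in\cA$ and $0\leq t\leq H$, let $x_a(t)$ be the first stop of $a$ of height at most $e^t$. Put
$$D_t(a,b)=e^t\big(\|\xi_b-\xi_a\|_{x_a(t)}+\|\Pi_b-\Pi_a\|_{x_a(t)}\big)$$
and $\cA(a,t)=\{b:D_t(a,b)\leq\delta\}$. We have $D_0\ll\epsilon$, so $\cA(a,0)=\cA$. We also have $D_{t+h}\ll e^{3h}D_t$ for $h\geq0$.

Let $b\in\cA(a,t)$. The point $x_a(t)$ has height $\gg e^t$ for the chart of $b$, and its distance to the endpoint of $b$ is at most $t+O(1)$. It is therefore at bounded distance from the point of height $e^t$ on the ray from that endpoint to $\xi_b$. The same is true of $x_b(t)$. Thus $d(x_a(t),x_b(t))=O(1)$. We can then divide $\cA(a,t)$ into a bounded number $N$ of classes, in each of which the points $x_b(t)$ are within $r/4$ of each other.

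Fix a large $h$ with $N<e^{h/4}$. Suppose that $D_{t+h}(b,b')\leq\delta$ whenever $t\leq H-h$ and $b,b'$ are in the same class of some $\cA(a,t)$. Then each such $\cA(a,t)$ is covered by $N$ sets $\cA(b,t+h)$. So $\cA$ is covered by at most $N^{H/h}<e^{H/4}$ sets $\cA(b,t)$ with $t>H-h$. Each of these has bounded cardinality, since its starting points are at bounded distance from each other. This is impossible for large $H$.

Hence there are $t\leq H-h$ and $b,b'$ in the same class with $D_{t+h}(b,b')>\delta$. This gives $D_t(b,b')\gg\delta$, while $D_t(b,b')\ll\delta$ by the triangle inequality. Take $x=x_b(t)$, $x^*=x_{b'}(t)$ and $y=x_b(0)$, with the charts of $b$ and $b'$.
\end{proof}

The second lemma chooses the direction in which we descend.

\begin{lem}\label{escape}
Consider a family of triples $(x,q,\ell)$, compact modulo $\Gamma$, where $q=q^x$, $q[x]\in K_0$ and $\ell\colon Z_q\to\CC^e$ is $\xi$-affine and non-constant. There is $c>0$ such that each triple has a point $x_1\in Z_q\cap\wt Y\cap B(x,1/c)$, with $q[x_1]\in K$, satisfying:
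\begin{enumerate}
\item $\dist(\ell,L)\geq c$ along every track from $x_1$;
\item if $[q,q']_x\leq c$ and $q'$ is full at $x$ with radius $r/2$, then $q'$ is full at $x_1$ with radius $c$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix a triple. Since $L\cap iL=0$, there is a complex linear form $\phi$, real on $L$, such that $\phi\circ\ell$ is not constant. We claim that, for some $x'\in Z_q\cap\wt Y$ arbitrarily near $x$, the leaf of $q[x']$ has a boundary point $\zeta\neq\xi$ with $\phi(\ell(\zeta))\notin\RR$. If $\phi\circ\ell$ is non-constant on the fibre of $q$ through such an $x'$, this is Lemma \ref{nonreal}. Otherwise $\phi\circ\ell$ is a non-constant holomorphic function of $q\in\CC^d$, and we choose a nearby fibre on which it is not real.

Go along this leaf from $x'$ to a point near $\zeta$, descend to $K_0$, and follow a long track. By Lemma \ref{descent}(1), we reach a stop $x_1$ at which $\dist(\ell(x_1),L)$ is much larger than $|d\ell|_{x_1}$. The same lemma then gives (1), and the path from $x'$ to $x_1$ gives (2). The path and the inequality at $x_1$ persist for nearby triples. We conclude by compactness.
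\end{proof}

\begin{proof}[Proof of Proposition \ref{double}]
Apply Lemma \ref{pair} with $\epsilon\to0$, and put $\rho=\rho_q(x)$. By \eqref{bottom} and \eqref{middle}, $\rho\to\infty$. The point $x$ is at bounded distance from the ray from $y$ to $\xi$. Decomposing $V$ under the translations along this geodesic, we get
$$\|u\|_x\ll\|u\|_y+\rho\,|\ip u\xi|\qquad(u\in V).$$
We apply this to $u=p_i^*-p_i$. Note that $\|p_i^*\|_x\ll1$ and $\|\xi\|_x\asymp1/\rho$. For all $i$ we have $\ip{p_i^*}\xi=\ip{p_i^*}{\xi-\xi^*}=O(\delta/\rho)$. For $i>d$ we have $\ip{p_i^*}\xi=\ip{p_i^*}{(\Pi^*-\Pi)\xi}=O(\delta/\rho^2)$. Therefore
\begin{equation}\label{close}
[q,q^*]_x\ll\delta,\qquad\|p_i^*-p_i\|_x\to0\quad(i>d).
\end{equation}

Define $\xi$-affine maps
$$\lambda(z)=\frac{\ip z{\xi^*}}{\ip z\xi},\qquad\mu(z)=\Big(\frac{\ip z{p_i-p_i^*}}{\ip z\xi}\Big)_{i>d}.$$
For every $w\in\CC^e$ they satisfy the identity
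\begin{equation}\label{ident}
\lambda\cdot(\bar q^*-w)=\bar q-(\lambda w+\mu).
\end{equation}

Let $\ell_w$ be the restriction of $(\lambda-1)w+\mu$ to $Z_q$. On $Z_q$, the numerator of $\mu$ has norm $\asymp\|\Pi^*-\Pi\|_x$. The component of $\xi^*-\xi$ orthogonal to $Z_q$ is $(\Pi-\Pi^*)\xi^*$, of norm $O(\delta/\rho^2)$. So \eqref{middle} gives
$$\max_{w\in\{0,v\}}\big(|\ell_w(x)|+|d\ell_w|_x\big)\asymp\delta .$$
On the other hand $\ell_w(y)=O(\epsilon)$ by \eqref{bottom}. By Lemma \ref{descent}(1), it follows that $|d\ell_w|_x\asymp\delta$ for some $w\in\{0,v\}$.

Apply Lemma \ref{escape} to $(x,q^x,\ell_w/\delta)$, and choose an infinite track from the resulting point $x_1$. Along it, $\lambda$ and $\mu$ have limits. By Lemmas \ref{descent}(1) and \ref{escape}(1), these limits satisfy the two inequalities of the proposition. Passing to a subsequence as $\epsilon\to0$, we may assume that they converge to $\lambda_0,\mu_0$. Put $s(w)=\lambda_0w+\mu_0$.

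Fix $H>0$, and let $x_2$ be the first stop of the track of height at most $H$. By \eqref{close} and Lemmas \ref{escape}(2) and \ref{descent}, all the charts $q_w$ and $q^*_w$, for $w\in F$, are full at $x_2$. They are also $O(\alpha+\delta)$-close to $q$ there.

In ball coordinates centred at $x$, the union of $B(x_2,1)$ and the rest of the track has euclidean diameter $O(H/\rho)$. Near this set, the euclidean gradient of $\lambda$ is $O(\delta)$, and that of $\mu$ is $o(\rho)$ by \eqref{close}. So $\lambda\to\lambda_0$ and $\mu\to\mu_0$ uniformly on $B(x_2,1)$.

Translate the first $d$ components of all the charts so that they vanish at $x_2$, and pass to the limit modulo $\Gamma$. By \eqref{ident}, the last $e$ components of the limit of $\lambda_0q_w^*$ are $\bar q-s(w)$. The limit pair thus carries $F\cup s(F)$ with error $O(\alpha+\delta)$, at a height $\asymp H$. Since $H$ is arbitrary, we are done.
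\end{proof}

\subsection{Proof of Proposition \ref{disc}.}
Let $L\subset\CC^e$ be a maximal real subspace all of whose finite subsets are patterns. We claim that $L$ contains a complex line. Suppose instead that $L\cap iL=0$. If $L\neq0$, choose $v\in L\setminus\{0\}$. If $L=0$, take $v$ from Lemma \ref{two}. In both cases $\{0,v\}+\delta\Phi$ is a pattern, for every finite $\Phi\subset L$ and every $\delta>0$.

Fix $N$, and apply Proposition \ref{double} to this pattern $2N$ times in succession. Let $s_1,\dots,s_{2N}$ be the maps obtained. There are $w\in\{0,v\}$ and a set $I$ of $N$ indices such that
$$\theta_i=\frac{s_i(w)-w}\delta\quad\text{satisfies}\quad|\theta_i|\ll1,\quad\dist(\theta_i,L)\gg1\qquad(i\in I).$$
The final set is an $O_N(\delta)$-pattern. For each $\varphi\in\Phi$ and each $I'\subset I$, it contains a point
$$w+\delta\Big(\varphi+\sum_{i\in I'}\theta_i\Big)+O_{N,\Phi}(\delta^2).$$
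Let $\delta\to0$. By Lemma \ref{closure}, the set $\Phi+\{\sum_{i\in I'}\theta_i:I'\subset I\}$ is a pattern, for some vectors $\theta_i$ satisfying the same bounds.

Now let $N\to\infty$. Arbitrarily many of the $\theta_i$ become arbitrarily close to each other. So there is $\theta$, again satisfying these bounds, such that $\Phi+\{0,\theta,\dots,j\theta\}$ is a pattern for every $j$. Letting $\Phi$ exhaust a dense subset of $L$, we may take $\theta$ independent of $\Phi$. By Lemma \ref{closure}, every finite subset of $L+\RR\theta$ is a pattern. This contradicts the maximality of $L$ and proves the claim.

After a unitary change of coordinates, $L$ contains the first coordinate axis of $\CC^e$. Take increasingly dense finite subsets of this axis, carried at a height $\asymp1$ with errors tending to zero. Pass to the limit modulo $\Gamma$. We get a pair $(x,q)$ with $q(x)=0$ and $q[x]\in K_0$, such that $q$ is full at $x$ with $d+1$ in place of $d$. This contradicts the definition of $d(\cP)$.
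\qed

\section{Closed saturated sets.}

\begin{prop}\label{interior}
A closed saturated set $\cM\subset\cX^\circ$ which is contained in no $\cX(\cP)$ has non-empty interior.
\end{prop}
\begin{proof}
Suppose that $\cM$ is nowhere dense. Apply Proposition \ref{steps} to $\cP_0$, with $T>(2c_1/c_0)^2$. Take $q$ from Proposition \ref{disc}. Moving along a leaf, we find $x$ with $q[x]\in K_0$ such that $q[z]\in\cM$ for all $z\in\wt Y$ near $x$.

\emph{Tracks which start near $q[x]$ stay near $\cM$.} A point $\epsilon$-close to $q[x]$ can be written $q'[x']$ with $[q',q]_{x'}\ll\epsilon$. Let $y$ be any point of a track for $q'$ issued from $x'$. Apply Lemma \ref{descent} with the roles of $q$ and $q'$ exchanged and with $z=y$. The leaf of $q[y]$ passes within $O(\epsilon)$ of $x'$, so $q[y]\in\cM$. Moreover $q'[y]$ is $O(\epsilon)$-close to $q[y]$.

\emph{Almost invariant functions.} The space $\cG$ carries a $G$-invariant measure. Combined with the area measure of the leaves, it gives a smooth measure $\nu$ on $\cX^\circ$. Choose compactly supported real vector fields $X_1,\dots,X_l$, tangent to the leaves, such that $\sum(X_if)^2$ is the squared norm of the leafwise gradient of $f$ near $K'$. The operator
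$$\mathcal L=-\sum X_i^*X_i=\sum(X_i+\dv X_i)X_i$$
is symmetric in $L^2(\nu)$, and equals the leafwise Laplacian near $K'$.

Let $O_j$ be the $1/j$-neighbourhood of $\cM\cap K'$. Let $v_j\geq0$ be a smooth function which vanishes near $\cM\cap K'$ and equals $j$ outside $O_j$. Let $P_t$ be the Feynman--Kac semigroup of $\mathcal L-v_j$. As $\cM$ is nowhere dense, there is a non-zero smooth $f\geq0$, vanishing on $\cM$, with support so close to $q[x]$ that $v_j$ vanishes along all the tracks considered above. A Brownian step lasts at least $T$. So Proposition \ref{steps}(1) and the Markov property give
$$\int P_tf\,d\nu=\int f\,P_t1\,d\nu\geq2^{-t/T-1}\int f\,d\nu .$$
The functions $P_tf$ are smooth, vanish on $\cM$, and have support in a fixed compact set. The inequality shows that $\|P_tf\|_2$ is not $O(e^{-t/T})$. So at some time its logarithmic derivative is at least $-1/T$. Normalising $P_tf$ at that time, we obtain $f_j$ with
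\begin{equation}\label{energy}
\|f_j\|_2=1,\qquad\sum_i\|X_if_j\|_2^2+\int v_jf_j^2\,d\nu\leq\frac1T .
\end{equation}
The mass of $f_j^2$ concentrates on $O_j\setminus\cM$, whose measure tends to zero. Hence $f_j\to0$ weakly in $L^2(\nu)$.

\emph{A positive commutator.} After passing to a subsequence, $(f_j)$ has a microlocal defect measure $\omega$ (see \cite{Ger}). This is a probability measure on the cosphere bundle such that $(Bf_j,f_j)\to\int b\,d\omega$, for every pseudodifferential operator $B$ of order zero with principal symbol $b$. It lies over $K'$. Since the $X_if_j$ are bounded in $L^2$, it is carried by the conormal bundle of the foliation.

A conormal vector at $(x,Z)$ is a covector on $\cG$ at $Z$. The invariant hermitian form on $T_Z\cG={\rm Hom}(Z,Z^\perp)$ identifies it with a linear map $\gamma\colon Z\to Z^\perp$. Put $A(z)=\ip{\gamma z}{\gamma z}$. Define $b_i(x,Z,\gamma)=X_i\psi_A(x)$, the derivative being taken with $A$ fixed. This function is smooth and homogeneous of degree zero in $\gamma\neq0$. Extend it to a real symbol, and let $B_i$ be a self-adjoint operator with this principal symbol. Then
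$$2\Re\sum_i(X_if_j,B_if_j)=-\sum_i\big(([X_i,B_i]+(\dv X_i)B_i)f_j,f_j\big).$$

The principal symbol of $[X_i,B_i]$ is the derivative of $b_i$ along the lift of $X_i$ to the cotangent bundle. The flow of $X_i$ preserves the map to $\cG$, so on the conormal bundle this lift keeps $(Z,\gamma)$ fixed. Thus the right-hand side tends to $-\int\Delta\psi_A\,d\omega\leq-c_0$. On the other hand,
$$\lim_j\sum_i\|B_if_j\|_2^2=\int|\nabla\psi_A|^2d\omega\leq c_1^2 .$$
By \eqref{energy} and the Cauchy--Schwarz inequality, $c_0\leq2c_1/\sqrt T$. This contradicts the choice of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $\cM$ be closed, saturated, and contained in no $\cX(\cP)$. By Proposition \ref{interior} it has non-empty interior. Its boundary is closed, saturated and nowhere dense. By the same proposition, this boundary lies in some $\cX(\cP)$. Since $\cX^\circ\setminus\cX(\cP)$ is connected and dense, $\cM=\cX^\circ$.
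\end{proof}

\section{Algebraic flows on subvarieties.}

We now prove Theorem \ref{main}. If $\dim U=\dim Y$, then $\pi(U)=Y$. So we assume that $0<\dim U<\dim Y$.

\subsection{Reduction to curves.}
We may replace $Y_0$ by $Y$ and $Z$ by the Zariski closure of $U$. If $U$ lies in a special ball, we replace $\BB$ by the smallest one; its quotient maps finitely onto $\langle Y\rangle$. Thus we may assume that $\langle Y\rangle=S$. Put $k=\dim Z$. Since $U$ is a component of $Z\cap\pi^{-1}(Y)$, Theorem \ref{AS} gives $k=\dim U+\df(Y)$.

Let $O\subset Y$ be a non-empty open set. If $\dim U>1$, consider the intersections $H$ of $\dim U-1$ hypersurfaces of large degree. Those which meet both $O$ and a branch of $\pi(U)$ transversally form a non-empty open set. Choose a very general $H$ among them. Then $Y_1=Y\cap H$ is irreducible of codimension $k-1$. Also $U\cap\pi^{-1}(H)$ contains a curve $U_1$ lying in no special ball. For every weakly special $S'$, the hypothesis of the theorem gives
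$$\dim(Y\cap S')\leq\max\big(\dim U-1,\ \dim S'-\df(Y)\big).$$
Hence $\dim(Y_1\cap S')\leq\max(0,\dim S'-k+1)$, and $Y_1$ has no atypical subvariety of positive dimension. If $\pi(U_1)$ is dense in $Y_1$, then $\pi(U)$ meets $O$.

We may therefore assume that $U$ is a curve lying in no special ball, and that $Y$ has codimension $k-1$ and no atypical subvariety of positive dimension. By Theorem \ref{AS}, $U$ is still Zariski dense in $Z$.

\subsection{Rescaling at the boundary.}
Let ${\bf Z}\subset\CC^n$ be the irreducible variety of dimension $k$ which contains $Z$. Call a point of ${\bf Z}\cap\partial\BB$ \emph{regular} if ${\bf Z}$ is smooth and transverse to $\partial\BB$ there.

The singular locus of ${\bf Z}$ lies in the zero set of a polynomial which does not vanish on $U$. The smooth points where transversality fails form a semi-algebraic set. This is a finite union of submanifolds of $\partial\BB$, whose tangent spaces lie in the complex tangent spaces of $\partial\BB$. A compact subset of such a submanifold is the zero set of a function holomorphic on $\BB$ and continuous on $\ol\BB$ (\cite{Rud}, Chapter 10). By Lemma \ref{jensen}, there is a regular point $\zeta\in\partial U$ which is neither a cusp nor on the boundary of a special ball.

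Suppose first that $k=1$, so that $Y=S$. Here we follow \cite{LM}. In suitable Siegel coordinates with $\zeta$ at infinity, $U$ contains a graph $u=O(1/\tau)$. It is therefore asymptotic to the unipotent orbit $t\mapsto(t+i,0)$. By Ratner's theorem \cite{Rat}, this orbit equidistributes in an orbit of a connected group $J$, which contains the translations of $\tau$ and in which $\Gamma\cap J$ is a lattice. If $J$ fixed $\zeta$, then, being unimodular, it would preserve the horospheres at $\zeta$, and $\zeta$ would be a cusp. So $J$ has no fixed point. As $J$ contains the translations of $\tau$, the submanifold $M_J$ is a ball with $\zeta$ on its boundary. It is not special, so $M_J=\BB$ and $\pi(U)$ is dense.

From now on $k\geq2$, and Sections 3 to 6 apply to $Y$. Choose Siegel coordinates $(\tau,u)$, with $u=(u',u'')\in\CC^{k-1}\times\CC^m$, in which $\zeta=0$ and ${\bf Z}$ is tangent at $0$ to the ball $Z_0=\{u''=0\}$. By \eqref{gx}, $g_x^{-1}Z$ tends to $Z_0$ as $x\to0$ in $Z$. For a special ball $W$, put
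$$h_W(x)=\sup\{\sinh d(z,W):z\in Z\cap B(x,1)\}>0 .$$

\begin{lem}\label{poly}
Let $x_j\to0$ in $Z$, and let $W_j$ be special balls. Along a subsequence, the functions $\sinh d(g_{x_j}z,W_j)/h_{W_j}(x_j)$ on $g_{x_j}^{-1}Z$ converge locally uniformly to $|P|/\rho$, where $P$ is a non-zero polynomial map on $Z_0$.
\end{lem}
\begin{proof}
We have $\sinh d(\cdot,W_j)=|f_j|/\rho$ for an affine map $f_j\colon\CC^n\to\CC^n$. The restrictions of such maps to ${\bf Z}$ form a finite dimensional space. After rescaling, we may assume that $f_j|_{\bf Z}\to f\neq0$.

The functions $\tau-\tau_x-2i(u-u_x)\cdot\ol{u_x}$ and $u'-u'_x$ are coordinates on a fixed neighbourhood of $0$ in ${\bf Z}$, and they depend continuously on $x$. Give them weights $2$ and $1$. Their composites with $g_x$ are $\rho(x)^2(\tau-i)$ and $\rho(x)u'$. Let $N$ be the weighted order of $f$ at $0$, and expand $f_j$ at $x_j$. After composition with $g_{x_j}$, the terms of weight at most $N$ form a polynomial of norm $\gg\rho(x_j)^N$. The remainder is $O(\rho(x_j)^{N+1})$ on compact sets. The lemma follows on dividing by the norm of this polynomial.
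\end{proof}

In particular, for each $R$ there is $C_R\geq1$ such that
\begin{equation}\label{doubling}
h_W(y)\geq h_W(x)/C_R
\end{equation}
for all $W$ and all $x,y\in Z$ near $0$ with $d(x,y)\leq R$.

\begin{prop}\label{leaf}
Let $\cP\supset\cP_0$ be a finite family. There is a leaf in $\cX^\circ\setminus\cX(\cP)$ whose image in $S$ is contained in $\ol{\pi(U)}$.
\end{prop}
\begin{proof}
We claim that there is $R$ with the following property. For every $x\in U$ over $S_1$ and close enough to $0$, there is $y\in U\cap B(x,R)$ over $S_1$ such that $\rho(y)\leq\rho(x)/2$, and such that $h_W(y)\geq2h_W(x)$ for all $W\in\cP$ with $h_W(x)\leq1$.

Otherwise, take points $x_j\to0$ for which this fails with $R=j$. The number of relevant $W$ is bounded. Along a subsequence, they give finitely many polynomial maps $P$ as in Lemma \ref{poly}, and the $g_{x_j}$ converge modulo $\Gamma$ to some $g$. By Lemma \ref{limit}, the limit of $g_{x_j}^{-1}U$ contains a component $\cC$ of $Z_0\cap g^{-1}\wt Y$. By Lemma \ref{span}(1), no $P$ vanishes on $\cC$. Lemma \ref{jensen}, applied to $g\cC$, gives points $z\in\cC$, with $gz$ over $S_0$, which tend to a finite boundary point where no $P$ vanishes. One of them satisfies $\rho(z)<1/2$ and $|P(z)|/\rho(z)>2$ for all $P$. Approximating it by points of $g_{x_j}^{-1}U$ gives a contradiction. This proves the claim.

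Iterate the claim, starting from a point of $U$ over $S_1$ very close to $0$. The successive moves have euclidean length $O(\rho)$, so all the points stay close to $0$. By \eqref{doubling}, after finitely many moves we have $h_W\geq1/C_R$ for all $W\in\cP$.

We thus obtain points $x_j\to0$ of $U$ over $S_1$ with $h_W(x_j)\geq1/C_R$ for all $W\in\cP$. Along a subsequence, $\gamma_jg_{x_j}\to g$ for some $\gamma_j\in\Gamma$. The ball $gZ_0$ lies in no member of $\cP$. The limit of the curves $\gamma_jU$ contains a component of $gZ_0\cap\wt Y$, whose image lies in $\ol{\pi(U)}$. By Lemma \ref{span}(2), this component is a leaf up to a discrete set.
\end{proof}

\subsection{Closure in $S$.}
Let $\cM$ be the union of the leaves whose image lies in $\ol{\pi(U)}$. Its complement is the saturation of an open set, so $\cM$ is closed in $\cX^\circ$. By Proposition \ref{leaf}, it is contained in no $\cX(\cP)$. By Theorem \ref{rigid}, $\cM=\cX^\circ$. Hence $\ol{\pi(U)}$ contains the smooth locus of $Y$. This proves Theorem \ref{main}.

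\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
We may assume that $\dim U>0$ and that $Z$ is the Zariski closure of $U$. Let $Y'$ be the Zariski closure of $\pi(U)$. Choose a component of $\pi^{-1}(Y)$ containing $U$. It has codimension $\df(Y)$ in a ball lying over $\langle Y\rangle$, and this ball contains $Z$. So $\dim U\geq\dim Z-\df(Y)$, and Theorem \ref{AS} gives $\df(Y')\leq\df(Y)$. As $Y'$ is not atypical, equality holds. Therefore $Y'$ has no atypical subvariety of positive dimension, and it is a component of $Y\cap\langle Y'\rangle$. Corollary \ref{cor1} now follows from Theorem \ref{main}.

In the situation of Corollary \ref{cor2}, every irreducible subvariety $Y'$ of positive dimension has $\langle Y'\rangle=S$. So Corollary \ref{cor1} applies and gives $\ol{\pi(U)}=Y$.
\end{proof}

\begin{exe}[Division algebras]\label{simple}
Let $n+1$ be an odd prime. Let $\Gamma$ come from a division algebra of degree $n+1$ over a CM field, with an involution of the second kind. The stabiliser of a special ball would generate a proper non-commutative subalgebra over the centre, and there is none. So Corollary \ref{cor2} applies to every subvariety of $S$.
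\end{exe}

\begin{exe}[Hypersurfaces and complete intersections]
Let $S$ be arbitrary. Corollary \ref{cor1} applies to every irreducible hypersurface which contains no weakly special subvariety of positive dimension. It also applies to very general complete intersections of very ample divisors, since these meet each of the countably many weakly special subvarieties of positive dimension properly.
\end{exe}

\begin{exe}[Irrational Noether--Lefschetz divisors]
Suppose that $\langle Y\rangle=S$, that $\dim Y\geq2$, and that $Y$ has no atypical divisor. Let $p\in V$ be any non-zero vector. By Theorem \ref{main}, the image of each component of $\{z\in\pi^{-1}(Y):\ip zp=0\}$ is either an algebraic divisor or topologically dense in $Y$.
\end{exe}

\begin{exe}[Mixed equations]
The product $Z\times Y_0$ cannot be replaced by an arbitrary algebraic subset of $\BB\times S$. Let $n\geq2$, and let $f$ be a rational function on $S$ with $f\circ\pi=z_2+O(|z|^2)$ at the origin. Let $U$ be the component through the origin of $\{f\circ\pi=z_1\}$. Then $f$ is bounded and non-constant on $\pi(U)$, so $\ol{\pi(U)}$ is not algebraic.
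\end{exe}

\end{document}
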